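\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Hankel determinants and the Pell equation]{Hankel determinants of D-finite series and the polynomial Pell equation}
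\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f=\sum b_nx^{-n-1}$ be a convergent series with integer coefficients that is algebraic or D-finite, or more generally has finitely many singularities, and let $H_n=\det(b_{i+l})_{0\le i,l\le n-1}$. We prove that either $|H_n|>c^{n^2}$ for some $c>1$ and infinitely many $n$, or $f$ lies in a field $\Q(x,\sqrt{T^2-4})$ with a monic polynomial $T$. In the second case $(H_n)$ is linear recurrent. Hence bounded, periodic, linear recurrent and P-recursive Hankel determinants, which are familiar from Catalan and Motzkin paths, occur only for series of degree at most two. We also prove the analogue of Khinchin's conjecture for Laurent series over a field of characteristic zero: an algebraic or D-finite series whose continued fraction has only finitely many distinct partial quotients is at most quadratic. The proofs combine Stahl's theorem on Pad\'e approximants with arithmetic arguments and with a maximum principle for the Desnanot--Jacobi identity.
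\end{abstract}

\maketitle

\section{Introduction}

\subsection{The theorems of Kronecker and P\'olya}\label{ss:KP}
For a sequence $(b_n)_{n\ge0}$ of complex numbers put
\[
f=\sum_{n\ge0}b_n\,x^{-n-1},\qquad H_n=\det\bigl(b_{i+l}\bigr)_{0\le i,l\le n-1},\qquad H_0=1 .
\]
Two classical results relate the Hankel determinants $H_n$ to the nature of $f$. Here $\cp$ denotes logarithmic capacity and $\Ch$ the Riemann sphere.

\begin{theorem}[Kronecker; P\'olya \cite{Pol}]\label{thm:KP}
\begin{enumerate}
\item[(i)] The series $f$ is rational if and only if $H_n=0$ for all large $n$.
\item[(ii)] If $E\subset\C$ is compact, $\Ch\setminus E$ is connected and $f$ extends holomorphically to $\Ch\setminus E$, then $\limsup|H_n|^{1/n^2}\le\cp E$.
\end{enumerate}
\end{theorem}

If the $b_n$ are integers and $\cp E<1$, it follows that $f$ is rational. Many generating functions of lattice paths lie just outside this range. The Catalan and the Motzkin numbers have $H_n=1$. The $q$-deformed metallic numbers have periodic Hankel determinants \cite{HP}. Cigler's determinants for the columns of a Motzkin triangle are Casorati determinants of fixed size \cite{Yu,Sun}, so they are linear recurrent, and Sun \cite{Sun} derives their bilinear recurrence from the Hirota--Miwa equation and from the Desnanot--Jacobi identity. In each of these examples $f$ is quadratic, and the proofs depend on this. Some series of higher degree also have explicit Hankel determinants, for instance that of the ternary trees \cite{GX}, but these determinants grow like $c^{n^2}$ with $c>1$.

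We show that the restriction to quadratic series is forced, and we determine which quadratic series occur.

\subsection{Results}\label{ss:results}
We say that $f$ \emph{has finitely many singularities} if it converges for large $|x|$ and there is a finite set $\Sigma\subset\Ch$ such that $f$ can be continued analytically along every path in $\Ch\setminus\Sigma$. Algebraic series have this property. So do convergent \emph{D-finite} series, that is, convergent solutions of linear differential equations with polynomial coefficients. A sequence is \emph{P-recursive} if it satisfies a linear recurrence with polynomial coefficients, and \emph{linear recurrent} if its generating function is rational.

\emph{Integer series $($Section~$\ref{sec:integer})$.} The main result is the following classification.

\begin{theorem}\label{thm:main}
Suppose that the $b_n$ are integers and that $f$ has finitely many singularities. The following are equivalent.
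\begin{enumerate}
\item[(a)] $\limsup|H_n|^{1/n^2}\le1$.
\item[(b)] The sequence $(H_n)$ is P-recursive.
\item[(c)] The sequence $(H_n)$ is linear recurrent.
\item[(d)] $f\in\Q\bigl(x,\sqrt{T^2-4}\,\bigr)$ for some monic $T\in\Q[x]$ of positive degree.
\end{enumerate}
\end{theorem}

Rational series are included in (d). The examples of Catalan and Motzkin type have $\deg T=1$. If $f$ is algebraic of degree at least $3$, or convergent, D-finite and transcendental, the theorem gives $c>1$ with $|H_n|>c^{n^2}$ for infinitely many $n$.

\emph{Continued fractions over a finite alphabet $($Section~$\ref{sec:alphabet})$.} Over any field $\kk$, a series $f=O(x^{-1})$ has a unique expansion
\begin{equation}\label{eq:CF}
f=\cfrac{\lambda_0}{a_1-\cfrac{\lambda_1}{a_2-\cfrac{\lambda_2}{a_3-\cdots}}}
\end{equation}
with $\lambda_j\in\kk^*$ and monic polynomials $a_j$ of positive degree. It terminates if and only if $f$ is rational. If $a_{j+1}=x-s_j$ for all $j$, then $b_n/\lambda_0$ counts Motzkin paths of length $n$ in which level steps at height $j$ have weight $s_j$ and down steps from height $j$ have weight $\lambda_j$.

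\begin{theorem}\label{thm:alphabet}
Let $\kk$ have characteristic $0$. Suppose that \eqref{eq:CF} does not terminate and that the pairs $(\lambda_j,a_{j+1})$ take only finitely many values. If $f$ is D-finite, then the sequence of these pairs is eventually periodic, and $f$ is quadratic over $\kk(x)$.
\end{theorem}

A conjecture that goes back to a question of Khinchin \cite{Khi} says that a real algebraic number with only finitely many distinct partial quotients has degree at most two. Its analogue for Laurent series follows.

\begin{corollary}\label{cor:khinchin}
Let $\kk$ have characteristic $0$, and let $F=[A_0;A_1,A_2,\dots]\in\kk((1/x))$ be an infinite regular continued fraction whose partial quotients $A_j\in\kk[x]$ lie in a finite set. Then $F$ is either quadratic, or transcendental and not D-finite.
\end{corollary}

Indeed, if $c_j$ is the leading coefficient of $A_j$, then $F-A_0$ has the expansion \eqref{eq:CF} with $a_j=A_j/c_j$, $\lambda_0=1/c_1$ and $\lambda_j=-1/(c_jc_{j+1})$, and algebraic series are D-finite. In characteristic $2$ the statement fails for the cubic series of Baum and Sweet \cite{BS}.

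\emph{Equality in P\'olya's bound $($Section~$\ref{sec:growth})$.} Stahl attached to every multivalued $f$ with finitely many singularities a system of cuts $\Delta$ of minimal capacity (Theorem~\ref{thm:stahl}). The first step towards Theorem~\ref{thm:main} is the following formula, which holds for complex coefficients.

\begin{theorem}\label{thm:growth}
If $f$ has finitely many singularities and its continuation is multivalued, then $\limsup|H_n|^{1/n^2}=\cp\Delta$.
\end{theorem}

Thus, for irrational $f$, condition (a) means that $\cp\Delta=1$. In this borderline case the continuation of $f$ across a single arc of $\Delta$ forces a linear relation between $1$, $f$ and $f^2$ (Proposition~\ref{prop:capone}).

\subsection{Related work}\label{ss:related}
\emph{Evaluations.} Periodic and linear recurrent Hankel determinants have been established for many families of quadratic series, by continued fractions \cite{WXZ,HP,HY} and by formulas of Christoffel type \cite{K23,Yu,Sun}; see also \cite{CS}. The implication (d)$\Rightarrow$(c) is the elementary part of Theorem~\ref{thm:main} and is in the spirit of these papers. We know of no earlier converse that allows series of higher degree.

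\emph{Integer power series.} By the theorem of P\'olya and Carlson \cite{Car}, an integer power series with radius of convergence $1$ is rational or has the unit circle as natural boundary. Proposition~\ref{prop:capone} is a counterpart for slit domains, where quadratic functions appear. It belongs to the family of arithmetic algebraization theorems developed in \cite{BoC,CDT}, and we use the box principle of Perelli and Zannier \cite{PZ}, which also appears in \cite{CDT}. The passage from quadratic series to the Pell equation (Lemma~\ref{lem:pell}) adapts the height argument of Bombieri and Cohen \cite{BC} and Zannier \cite{Zan}.

\emph{Pad\'e approximation.} Our analytic input is Stahl's theorem \cite{St85,St97}. Much finer asymptotics are known when the branch points are of special type and in general position \cite{AY}, and they indicate the formula of Theorem~\ref{thm:growth}. We need it without such hypotheses. The cancellation in Step~3 of \S\ref{ss:proofalpha} is a simple form of the contour deformation used in Riemann--Hilbert analysis, as in \cite{AY}.

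\emph{Finite alphabets.} For self-adjoint discrete Schr\"odinger operators, Remling \cite{Rem}, following Kotani, proved that a finitely valued potential with some absolutely continuous spectrum is eventually periodic. This is the closest earlier result to Theorem~\ref{thm:alphabet}, and it suggested Step~3 of the proof. It depends on positivity, which is absent here. Transcendence criteria for continued fractions of Laurent series in characteristic $0$, such as the recent ones of \cite{AMRS}, assume a special structure, for example quasi-periodicity. The same is true for real numbers \cite{Bug}.

To the best of our knowledge, Theorems~\ref{thm:main} and~\ref{thm:alphabet}, Corollary~\ref{cor:khinchin}, and Theorem~\ref{thm:growth} in this generality are new.

\subsection{Organization and notation}\label{ss:notation}
Section~\ref{sec:prelim} recalls continued fractions and Stahl's theorem. Theorems~\ref{thm:growth}, \ref{thm:main} and~\ref{thm:alphabet} are proved in Sections~\ref{sec:growth}, \ref{sec:integer} and~\ref{sec:alphabet}. The last of these is independent of the other two. Section~\ref{sec:remarks} discusses the hypotheses.

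\emph{General conventions.} The degree of a Laurent series $cx^m+c'x^{m-1}+\cdots$ with $c\ne0$ is $m$, and $O(x^r)$ stands for a series of degree at most $r$. We write $\|P\|_E=\max_E|P|$ and $V(x_1,\dots,x_n)=\prod_{i<l}(x_l-x_i)$. The letter $C$ denotes positive constants that may change from line to line. Standard facts on capacity, Green functions and Fekete points are taken from \cite{Ran}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Continued fractions and Hankel determinants}\label{ss:CF}
For a polynomial $P$ let $L(P)$ be the coefficient of $x^{-1}$ in $Pf$, so that $L(x^n)=b_n$. For a polynomial $\chi$ put
\[
H_n[\chi]=\det\bigl(L(x^{i+l}\chi)\bigr)_{0\le i,l\le n-1}.
\]
This determinant does not change if the monomials $x^i$ and $x^l$ are replaced by any monic polynomials of the same degrees. For another Laurent series $\varphi$ we write $L_\varphi$ and $H_n(\varphi)$ for the objects $L$ and $H_n$ formed with $\varphi$. They do not depend on the polynomial part of $\varphi$.

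The following facts on \eqref{eq:CF} are standard \cite[Chapter~2]{NS}. Let $(p_j)$ and $(q_j)$ be the solutions of
\begin{equation}\label{eq:rec}
y_{j+1}=a_{j+1}y_j-\lambda_jy_{j-1}
\end{equation}
with $p_{-1}=-1$, $p_0=0$, $q_{-1}=0$, $q_0=1$. Put $n_j=\deg q_j$, $R_j=q_jf-p_j$ and $h_j=\lambda_0\cdots\lambda_{j-1}$. Let $f_j=\lambda_j/(a_{j+1}-f_{j+1})$ be the tails of \eqref{eq:CF}, with $f_0=f$. Then
\begin{equation}\label{eq:basic}
\deg R_j=-n_{j+1},\qquad R_j=f_jR_{j-1},\qquad p_jq_{j-1}-p_{j-1}q_j=q_jR_{j-1}-q_{j-1}R_j=h_j .
\end{equation}
If the fraction terminates, the last remainder is $0$. We have $H_n\ne0$ exactly when $n$ is one of the $n_j$. For $n_j\le n<n_{j+1}$ the diagonal Pad\'e approximant $[n/n]$ of $f$ is $p_j/q_j$. Heine's formula reads
\begin{equation}\label{eq:heine}
H_n\,q_j(a)=(-1)^nH_n[x-a]\qquad(n=n_j).
\end{equation}

\begin{lemma}\label{lem:gap}
Let $0\le k_0<k_1$, and suppose that $H_k(\varphi)=0$ for all integers $k$ with $k_0<k\le k_1$. Then there is a polynomial $Z\ne0$ of degree at most $k_0$ such that $Z\varphi$ differs from a polynomial by $O(x^{-k_1})$.
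\end{lemma}

\begin{proof}
Remove the polynomial part of $\varphi$ and take for $Z$ the last denominator $q_j$ with $n_j\le k_0$. Either $R_j=0$ or $n_{j+1}>k_1$.
\end{proof}

\subsection{Stahl's theorem}\label{ss:stahl}
The following theorem is due to Stahl \cite{St85,St97}. See also \cite{AY} for the structure of $\Delta$ when the set of singularities is finite.

\begin{theorem}[Stahl]\label{thm:stahl}
Suppose that $f$ has finitely many singularities and that its continuation is multivalued. There is a compact set $\Delta\subset\C$ such that $D=\Ch\setminus\Delta$ is connected, $f$ extends to a single-valued holomorphic function on $D$, and the following holds.
\begin{enumerate}
\item[(i)] $\Delta$ is the disjoint union of a finite set $S$ and of finitely many, and at least one, open analytic arcs with endpoints in $S$.
\end{enumerate}
Let $\Delta_0$ be the closure of the union of the arcs, $\omega$ its equilibrium measure, and
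\[
g(x)=\int\log|x-y|\,d\omega(y)-\log\cp\Delta
\]
its Green function, which is continuous on $\C$, zero on $\Delta_0$ and positive elsewhere.
\begin{enumerate}
\item[(ii)] Every point of an arc has a connected neighbourhood $U$, cut by the arc into two parts $U^+,U^-\subset D$, with these properties. The restrictions of $f$ to $U^\pm$ extend to holomorphic functions $f^\pm$ on $U$, and $\rho=f^+-f^-$ is not identically zero. The function $G$ that equals $\pm g$ on $U^\pm$ and $0$ on the arc is harmonic in $U$.
\item[(iii)] $\frac1n\log\bigl|f-[n/n]\bigr|\to-2g$ in capacity, and hence in area measure, on compact subsets of $D\setminus\{\infty\}$.
\item[(iv)] The normalized counting measures of the zeros of $q_j$ converge weakly to $\omega$.
\end{enumerate}
\end{theorem}

The harmonicity of $G$ is Stahl's symmetry property. Isolated singularities of $f$ are counted as points of $S$.

We also use the compactness theorem for subharmonic functions \cite[Theorem~4.1.9]{Hor}. A sequence $(u_k)$ of subharmonic functions on a domain that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence that converges in $L^1_{\rm loc}$ to a subharmonic function $u$. Along this subsequence
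\begin{equation}\label{eq:hartogs}
\limsup\,\max_E(u_k-\psi)\le\max_E(u-\psi)
\end{equation}
for every compact set $E$ and every continuous function $\psi$.

Let $\hat p_j,\hat q_j,\hat R_j$ be $p_j,q_j,R_j$ divided by $\|q_j\|_{\Delta_0}$. On $U$ put $R_j^\pm=q_jf^\pm-p_j$, and define $\hat R_j^\pm$ likewise.

\begin{lemma}\label{lem:asym}
In the situation of Theorem~\ref{thm:stahl}, with $n=n_j\to\infty$:
\begin{enumerate}
\item[(i)] $n_{j+1}/n_j\to1$.
\item[(ii)] $|\hat q_j|\le e^{ng}$ on $\C$, and $\frac1n\log|\hat q_j|\to g$ in $L^1_{\rm loc}(\C)$.
\item[(iii)] On compact subsets of $D\setminus\{\infty\}$ we have $\frac1n\log|\hat R_j|\to-g$ in measure and $|\hat R_j|\le e^{-ng+o(n)}$ uniformly.
\item[(iv)] On compact subsets of $U$ we have $|\hat R^\pm_j|\le e^{\mp nG+o(n)}$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Theorem~\ref{thm:stahl}(iii) to the indices $n_j$ and $n_{j+1}-1$, which give the same approximant.

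(ii) The inequality is the Bernstein--Walsh lemma. By Theorem~\ref{thm:stahl}(iv), a subsequential limit $u$ of $\frac1n\log|\hat q_j|$ has Riesz measure $\omega$. So $u-g$ is harmonic and non-positive on $\C$, hence constant. The constant is $0$ by \eqref{eq:hartogs} with $E=\Delta_0$.

(iii), (iv) Since $\hat p_j$ is the polynomial part of $\hat q_jf$, Cauchy's formula gives $|\hat p_j|\le C^n$ on any fixed compact set. Hence the subharmonic functions $\frac1n\log|\hat R_j|$ and $\frac1n\log|\hat R_j^\pm|$ are locally uniformly bounded above. The first of them tends to $-g$ in measure, by (ii) and Theorem~\ref{thm:stahl}(iii). On $U^+$ we have $\hat R_j^+=\hat R_j$, and on $U^-$ we have $\hat R_j^+=\hat R_j+\rho\hat q_j$. Therefore $\frac1n\log|\hat R_j^+|\to-G$ in measure on compact subsets of $U$, and the same argument applies to $\hat R_j^-$. The uniform bounds follow from \eqref{eq:hartogs}.
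\end{proof}

\section{The growth of Hankel determinants}\label{sec:growth}

Stahl's theorem does not bound an individual determinant $H_n$ from below, since $H_n$ may vanish. It does show that $H_n[\chi]$ is large for some polynomial $\chi$ of small degree. The Desnanot--Jacobi identity then allows us to remove $\chi$.

\subsection{A maximum principle for the Desnanot--Jacobi identity}\label{ss:DJ}
Fix $r\ge1$. Let $M(n,m)$ be the maximum of $|H_n[\chi]|$ over all monic polynomials $\chi$ of degree $m$ with zeros in the disc $|x|\le r$.

\begin{lemma}\label{lem:DJ}
Suppose that $f$ converges for large $|x|$, and let $\beta$ be a real number with $\limsup n^{-2}\log|H_n|<\beta$. There is a constant $C$ such that
\[
\log M(N,m)\le\beta N^2+C(Nm+1)\qquad(0\le m\le N).
\]
\end{lemma}

\begin{proof}
Let $n,m\ge1$, and write a polynomial $\chi$ as above in the form $(x-a)\chi_0$. The Desnanot--Jacobi identity for the matrix $\bigl(L((x-a)^{i+l}\chi_0)\bigr)_{0\le i,l\le n}$ is
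\[
H_n[\chi]^2=H_n[\chi_0]\,H_n[(x-a)\chi]-H_{n+1}[\chi_0]\,H_{n-1}[(x-a)\chi].
\]
Hence
\begin{equation}\label{eq:toda}
M(n,m)^2\le M(n,m-1)\,M(n,m+1)+M(n+1,m-1)\,M(n-1,m+1).
\end{equation}
Let $N\ge1$ and consider the rectangle $0\le n\le2N$, $0\le m\le N$. Since $|b_k|\le C^{k+1}$, we have $\log M(n,m)\le C_0N^2$ on it, with $C_0\ge0$ independent of $N$. Choose $C_1\ge0$ with $\log|H_n|\le\beta n^2+C_1$ for all $n$. Put $\kappa=C_0+4|\beta|$, $\kappa'=\kappa+|\beta|+1$ and
\[
B(n,m)=\beta n^2+C_1+\kappa\,(n-N)^2+\kappa'\,m\,(2N-m).
\]
Then $\log M\le B$ on the side $m=0$ by the choice of $C_1$. The same holds on the other three sides, where $B\ge C_0N^2$. At an interior point
\begin{align*}
B(n,m-1)+B(n,m+1)&=2B(n,m)-2\kappa',\\
B(n+1,m-1)+B(n-1,m+1)&=2B(n,m)+2(\beta+\kappa-\kappa'),
\end{align*}
and both right-hand sides are at most $2B(n,m)-2$. Let $\mu$ be the maximum of $Me^{-B}$ on the rectangle. If $\mu>1$, it is attained at an interior point, and \eqref{eq:toda} gives $\mu^2\le2e^{-2}\mu^2$, which is absurd. So $\mu\le1$. Taking $n=N$ gives the lemma.
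\end{proof}

\subsection{Proof of Theorem \texorpdfstring{\ref{thm:growth}}{1.5}}\label{ss:lower}
By Theorem~\ref{thm:KP}(ii), only the lower bound has to be proved. Choose $r$ so that $\Delta$ lies in the disc $|x|\le r$, and fix $0<\delta<\frac12$. The constants $C$ below do not depend on $\delta$. Let $n=n_j$ be large. By Lemma~\ref{lem:asym}(i) there is $k>j$ such that $m=n_k-n$ satisfies $\delta n\le m\le2\delta n$. Put
\[
W=\hat p_k\hat q_j-\hat p_j\hat q_k=\hat q_k\hat R_j-\hat q_j\hat R_k,\qquad
\cK(x,y)=\frac{\hat q_k(x)\hat q_j(y)-\hat q_j(x)\hat q_k(y)}{x-y}.
\]
Then $W$ is a polynomial of degree less than $m$, and $\cK$ is a polynomial of degree less than $n+m$ in each variable.

\emph{Step 1: a reproducing identity.} Let $L$ act on the variable $y$. For a polynomial $P$, the series $L\bigl(P(y)/(x-y)\bigr)$ in $1/x$ is the part of $Pf$ of negative degree. If $0\le l<n$, then by \eqref{eq:basic} this part equals $x^l\hat R_j$ for $P=x^l\hat q_j$, and $x^l\hat R_k$ for $P=x^l\hat q_k$. Hence
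\begin{equation}\label{eq:repro}
L\bigl(\cK(x,y)\,y^l\bigr)=W(x)\,x^l\qquad(0\le l<n).
\end{equation}

\emph{Step 2: two estimates.} For $y\in\Delta_0$ and $x$ on the level set $g=\eta>0$, Lemma~\ref{lem:asym}(ii) bounds $|\cK(x,y)|$ by $e^{2\eta n}$ times a constant depending on $\eta$. By the maximum principle, and since $\eta$ is arbitrary,
\begin{equation}\label{eq:Kbound}
|\cK|\le e^{o(n)}\quad\text{on }\Delta_0\times\Delta_0 .
\end{equation}
Fix a closed disc in $D\setminus\{\infty\}$. By Lemma~\ref{lem:asym}(ii),(iii) it contains a point $x_0$, depending on $j$, at which $|\hat q_k\hat R_j|=e^{mg(x_0)+o(n)}$ and $|\hat q_j\hat R_k|=e^{-mg(x_0)+o(n)}$. So $|W(x_0)|\ge1$ for large $n$. For every $y\in\C$ we have
\[
\int\log|x-y|\,d\omega(x)=g(y)+\log\cp\Delta\ge\log|x_0-y|-C.
\]
Summing over the zeros $y$ of $W$ gives $\int\log|W|\,d\omega\ge-Cm$. Averaging with respect to $\omega^{\otimes n}$, we therefore find $x_1,\dots,x_n\in\Delta_0$ with
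\begin{equation}\label{eq:VW}
\log\Bigl|V(x_1,\dots,x_n)\prod_iW(x_i)\Bigr|\ge\binom n2\log\cp\Delta-Cnm .
\end{equation}

\emph{Step 3: interpolation.} Let $\xi=(\xi_1,\dots,\xi_{n+m})$ be Fekete points of $\Delta_0$, so that $\log|V(\xi)|\ge\binom{n+m}2\log\cp\Delta$. Let $\ell_1,\dots,\ell_{n+m}$ be the corresponding Lagrange polynomials. Then $\cK(x,y)=\sum_a\cK(x,\xi_a)\ell_a(y)$.

For a set $I$ of $n$ indices put $\chi_I=\prod_{b\notin I}(y-\xi_b)$. If $a\in I$, then $\ell_a$ is $\chi_I/\chi_I(\xi_a)$ times the Lagrange polynomial of $\xi_a$ for the nodes $\xi_I=(\xi_b)_{b\in I}$. Hence
\[
\det\bigl(L(\ell_a\,y^l)\bigr)_{a\in I,\ 0\le l<n}
=\pm\frac{H_n[\chi_I]}{V(\xi_I)\prod_{a\in I}\chi_I(\xi_a)}
=\pm H_n[\chi_I]\,\frac{V(\xi_{I^c})}{V(\xi)} .
\]
Put $x=x_i$ in \eqref{eq:repro} and take the determinant with respect to $i$ and $l$. The Cauchy--Binet formula gives
\[
V(x_1,\dots,x_n)\prod_iW(x_i)=\sum_I\pm\det\bigl(\cK(x_i,\xi_a)\bigr)_{i,\ a\in I}\;H_n[\chi_I]\,\frac{V(\xi_{I^c})}{V(\xi)} .
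\]
There are at most $2^{n+m}$ terms, and $|V(\xi_{I^c})|\le(2r)^{m^2}$. With \eqref{eq:Kbound} and \eqref{eq:VW} we obtain
\[
\log M(n,m)\ge n^2\log\cp\Delta-C\delta n^2-o(n^2).
\]
Compare this with Lemma~\ref{lem:DJ}, let $n\to\infty$, and then let $\delta\to0$. It follows that $\beta\ge\log\cp\Delta$ for every $\beta>\limsup n^{-2}\log|H_n|$. \qed

\section{Integer series}\label{sec:integer}

\subsection{Cuts of capacity one}\label{ss:capone}

\begin{proposition}\label{prop:capone}
In the situation of Theorem~\ref{thm:stahl}, suppose that the $b_n$ are integers and that $\cp\Delta=1$. Then $f$ is quadratic over $\Q(x)$.
\end{proposition}

\begin{proof}
Suppose not. As $f$ is irrational and has rational coefficients, $1,f,f^2$ are then linearly independent over $\C(x)$. We work with the Gaussian integers $\Z[i]$.

\emph{Step 1: an auxiliary function.} We claim that for every $\eps>0$ and every sufficiently large even $N$ there are $P_0,P_1,P_2\in\Z[i][x]$ of degree less than $N$, not all zero, with
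\begin{equation}\label{eq:aux}
\|P_\nu\|_{\Delta}\le e^{24\eps N}\quad(\nu=0,1,2),\qquad F:=P_0+P_1f+P_2f^2=O(x^{-3N/2}).
\end{equation}
Let $E$ be the union of a set $\{g\le\eta\}$ and of small closed discs around the isolated points of $\Delta$, chosen so that $1\le\cp E<e^\eps$. There are monic polynomials $T_l$ of degree $l$ with $\|T_l\|_E\le Ce^{\eps l}$.

Put $A=\lceil e^{21\eps N}\rceil$. Let $k_0,\dots,k_{N-1}\in\Z[i]$ have real and imaginary parts in $[0,A)$. We can choose $\theta_{N-1},\dots,\theta_0$ in turn, with real and imaginary parts in $[0,1)$, so that $\sum_l(k_l+\theta_l)T_l\in\Z[i][x]$. For large $N$ this yields $A^{2N}$ distinct polynomials of degree less than $N$ whose norm on $E$ is at most $Ae^{2\eps N}$. We thus have $A^{6N}$ triples, each with its series $P_0+P_1f+P_2f^2$.

Suppose that the difference of two of these series is $F=cx^{-M}+\cdots$ with $c\neq0$ and $-N<M<3N/2$. Let $g_E$ be the Green function of $\Ch\setminus E$. The function $\log|F|+Mg_E$ is subharmonic in $\Ch\setminus E$, and its value at $\infty$ is $\log|c|-M\log\cp E$. By the maximum principle
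\[
|c|\le CAe^{2\eps N}(\cp E)^M\le\tfrac13Ae^{4\eps N}
\]
for large $N$. So, once the preceding coefficients are fixed, the coefficient of $x^{-M}$ takes at most $(Ae^{4\eps N})^2$ values on our set of triples. There are fewer than $5N/2$ exponents $M$ in the stated range. The corresponding lists of coefficients therefore take at most $(Ae^{4\eps N})^{5N}<A^{6N}$ values. Two triples have the same list, and their difference satisfies \eqref{eq:aux}.

\emph{Step 2: continuation across an arc.} Let $\eps\to0$ and $N\to\infty$ along a sequence for which \eqref{eq:aux} can be solved. By linear independence, $F=cx^{-M}+\cdots$ with $M\ge3N/2$ and $c\in\Z[i]\setminus\{0\}$. The Bernstein--Walsh lemma gives $|P_\nu|\le e^{Ng+o(N)}$ on $\C$. The functions
\[
u_N=\frac1M\log|F|+g
\]
are subharmonic in $D$, including the point $\infty$. Since $\cp\Delta=1$, we have $u_N(\infty)=\frac1M\log|c|\ge0$. On compact subsets of $D\setminus\{\infty\}$ we have $u_N\le\frac53g+o(1)$. By the maximum principle the $u_N$ are also uniformly bounded above near $\infty$.

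A subsequence therefore converges in $L^1_{\rm loc}(D)$ to a subharmonic function $u$ with $u\le\frac53g$, and $u(\infty)\ge0$ by \eqref{eq:hartogs}. The function $u$ is bounded above, and $\limsup u\le0$ at all boundary points of $D$ except possibly the finitely many isolated ones. By the extended maximum principle $u\le0$. Hence $u\equiv0$.

Now take $U$ as in Theorem~\ref{thm:stahl}(ii) and put
\[
u_N^+=\frac1M\log\bigl|P_0+P_1f^++P_2(f^+)^2\bigr|+G .
\]
Because $G$ is harmonic, these functions are subharmonic in $U$. They agree with $u_N$ on $U^+$, and $u_N^+\le\frac23g+G+o(1)$ locally uniformly in $U$. A further subsequence converges to a subharmonic function $u^+$ on $U$ that satisfies
\[
u^+=0\ \text{ on }U^+,\qquad u^+\le-\tfrac13g<0\ \text{ on }U^- .
\]
Thus $u^+\le0$ almost everywhere, and hence everywhere, in $U$. So $u^+$ attains its maximum at an interior point without being constant. This is a contradiction.
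\end{proof}

\subsection{The Pell equation}\label{ss:pell}

\begin{lemma}\label{lem:pell}
Suppose that the $b_n$ are integers, that $f$ is quadratic over $\Q(x)$, and that $\limsup|H_n|^{1/n^2}\le1$. Then $\Q(x,f)=\Q(x,w)$, where $w^2-Tw+u=0$ with $u\in\Q^*$ and a monic polynomial $T\in\Q[x]$ of positive degree.
\end{lemma}

\begin{proof}
Let $A_0f^2+A_1f+A_2=0$ with $A_\nu\in\Z[x]$ and $A_0\neq0$, and let $\bar f\in\Q((1/x))$ be the other root. The smooth projective curve $X$ with function field $\Q(x,f)$ has two rational points $\infty_+$ and $\infty_-$ over $x=\infty$, corresponding to $f$ and $\bar f$. We show that the class $\mathfrak d$ of $\infty_+-\infty_-$ has finite order. This is trivial in genus $0$, so assume that the genus is positive.

Let $n=n_j$ be large. By \eqref{eq:heine} and Lemma~\ref{lem:DJ} with $m=1$ and arbitrary $\beta>0$, the polynomial $H_nq_j$ has integer coefficients of size at most $e^{o(n^2)}$. The same holds for $H_np_j$, which is the polynomial part of $H_nq_jf$.

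The function $A_0R_j$ on $X$ has no poles outside $\infty_\pm$. Its norm is the non-zero polynomial
\[
N_j=A_0\,\bigl(A_0p_j^2+A_1p_jq_j+A_2q_j^2\bigr).
\]
We have $\deg R_j=-n_{j+1}$ and $\deg(q_j\bar f-p_j)=n+\deg(\bar f-f)$. So both $\deg N_j$ and $n_{j+1}-n$ are bounded. It follows that
\[
\operatorname{div}(A_0R_j)=n\,(\infty_+-\infty_-)+E_j,
\]
where the sum of the absolute values of the multiplicities in $E_j$ is bounded, and every point of $E_j$ is $\infty_\pm$ or lies over a zero of $N_j$. Since $H_n^2N_j$ has integer coefficients of size at most $e^{o(n^2)}$, these zeros have logarithmic Weil height $o(n^2)$.

The N\'eron--Tate height $\hat h$ on the Jacobian is a non-negative quadratic form that vanishes only at torsion points, and $\hat h(P-\infty_+)\le C\,\bigl(1+h(x(P))\bigr)$, where $h$ is the Weil height \cite[Part~B]{HS}. Hence $n^2\hat h(\mathfrak d)=\hat h(E_j)=o(n^2)$, and $\mathfrak d$ has finite order $t$.

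Let $w\in\Q(x,f)$ have the divisor $t(\infty_--\infty_+)$ and the expansion $x^t+\cdots$ at $\infty_+$. Its norm is a constant $u\neq0$, its trace is a monic polynomial $T$ of degree $t$, and $w\notin\Q(x)$.
\end{proof}

\begin{lemma}\label{lem:band}
Let $T\in\C[x]$ be monic of degree $t\ge1$, let $\kappa\in\C^*$, and let $w=x^t+\cdots$ satisfy $w^2-Tw+\kappa^{2t}=0$. If $f\in\C(x,w)$, then the sequence $\bigl(\kappa^{-n(n-1)}H_n\bigr)$ is linear recurrent.
\end{lemma}

\begin{proof}
Replacing $f(x)$ by $\kappa f(\kappa x)$, we may assume that $\kappa=1$, so that $w+w^{-1}=T$. Write $f=(a+bw^{-1})/c$ with polynomials $a,b,c$, where $c$ is monic of degree $\gamma$.

Consider the map that sends a pair $(p,q)$ of polynomials of degree less than $n$ to the coefficients of $x^{n-1},\dots,x^{-n}$ in $p+qf$. Order the source basis as $(1,0),(0,1),(x,0),(0,x),\dots$ and the target basis as $1,x^{-1},x,x^{-2},\dots$. The determinant of the map is then $H_n$.

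For $l=kt+s$ with $k\in\Z$ and $0\le s<t$ put $e_l=x^sw^k=x^l+\cdots$. For $l\ge0$ let $\pi_l=x^s(w^k+w^{-k})$ if $k\ge1$, and $\pi_l=x^s$ if $k=0$. This is a monic polynomial of degree $l$. Multiplication by $c$ and the passage to the bases $(\pi_l)$ and $(e_l)$ are unitriangular operations. Hence $H_n$ is the leading principal minor of order $2n$ of the infinite matrix whose columns are the expansions of
\[
c\pi_0,\ \ (a+bw^{-1})\pi_0,\ \ c\pi_1,\ \ (a+bw^{-1})\pi_1,\ \dots
\]
with respect to $e_\gamma,e_{\gamma-1},e_{\gamma+1},e_{\gamma-2},\dots$.

Every element of $\C[x,w,w^{-1}]$ is a finite linear combination of the $e_l$, and $we_l=e_{l+t}$. So this is a band matrix, of width $d$ say, and its diagonals are eventually periodic with period $2t$. Consider the minors formed by the first $m$ columns and by $m$ rows that include the first $m-d$ rows and lie among the first $m+d$ rows. For $m\ge d$ they form a vector of fixed length. Expansion along the last column gives a linear recursion in $m$ for this vector, with eventually periodic matrices. The leading principal minors are therefore linear recurrent, and so are those of even order.
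\end{proof}

\subsection{Proof of Theorem \texorpdfstring{\ref{thm:main}}{1.2}}\label{ss:proofmain}
Lemma~\ref{lem:band} with $\kappa=1$ gives (d)$\Rightarrow$(c), and (c)$\Rightarrow$(b) is trivial. A P-recursive sequence is bounded by $e^{O(n\log n)}$, so (b)$\Rightarrow$(a).

Assume (a). If $f$ is rational, (d) holds. Otherwise infinitely many of the integers $H_n$ are non-zero, so that $\limsup|H_n|^{1/n^2}=1$. Finite sets have capacity $0$, so by Theorem~\ref{thm:KP}(ii) the continuation of $f$ is multivalued. Theorem~\ref{thm:growth} gives $\cp\Delta=1$, and by Proposition~\ref{prop:capone} the series $f$ is quadratic.

Let $T$ and $u$ be as in Lemma~\ref{lem:pell}, and choose $\kappa$ with $\kappa^{2\deg T}=u$. By Lemma~\ref{lem:band}, $H_n=\kappa^{n(n-1)}c_n$, where $(c_n)$ is linear recurrent and not eventually zero. Thus $0<\limsup|c_n|^{1/n}<\infty$, and so $|\kappa|=\limsup|H_n|^{1/n^2}=1$. As $u$ is rational, $u=\pm1$. The polynomial $T_1=T^2-2u$ satisfies $T_1^2-4=T^2(T^2-4u)$. Hence $\Q(x,f)=\Q\bigl(x,\sqrt{T_1^2-4}\,\bigr)$, which is (d). \qed

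\section{Continued fractions over a finite alphabet}\label{sec:alphabet}

Here $f$ need not have integer coefficients, and we have no information on $\cp\Delta$. We use instead a quadratic form attached to the $j$-th step of the continued fraction. Up to an exponentially small error it changes sign across the arcs of $\Delta$. Products of two of its coefficients are therefore almost single-valued, and arithmetic shows that they are almost rational.

\subsection{Reduction to a number field}\label{ss:reduction}
Let $f$ be as in Theorem~\ref{thm:alphabet}. We call the pairs $(\lambda_j,a_{j+1})$ \emph{letters}. Let $\Lambda\subset\kk$ be a finitely generated $\Q$-algebra that contains the coefficients of all letters and of a differential equation for $f$. We may assume that the following elements are invertible in $\Lambda$: all $\lambda_j$, one coefficient of the differential equation, and one coefficient of the difference of any two distinct letters.

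The quotient of $\Lambda$ by a maximal ideal is a number field $K$. The image of $f$ in $K[[1/x]]$ is D-finite, and its expansion \eqref{eq:CF} is the image of that of $f$, with distinct letters remaining distinct. An eventually periodic continued fraction is quadratic. So it suffices to prove eventual periodicity when $\kk=K$ is a number field, which we embed in $\C$. Let $\cO_K$ be its ring of integers.

\subsection{Proof of Theorem \texorpdfstring{\ref{thm:alphabet}}{1.3}}\label{ss:proofalpha}
We write $n=n_j$. All constants are independent of $j$, and the differences $n_{j+1}-n_j$ are bounded.

\emph{Step 1: the quadratic form.} Put $f_j^*=q_{j-1}/q_j$, so that $f_0^*=0$ and $f_{j+1}^*=1/(a_{j+1}-\lambda_jf_j^*)$. For variables $s,t$ let
\begin{equation}\label{eq:Phi}
\Phi_j(s,t)=h_j^{-1}\,(q_js+q_{j-1}t)(R_js+R_{j-1}t)=v_0s^2+v_1st+v_2t^2 .
\end{equation}
By \eqref{eq:basic},
\begin{equation}\label{eq:v}
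v_0=\frac{f_j}{1-f_jf_j^*},\qquad v_1=\frac{1+f_jf_j^*}{1-f_jf_j^*},\qquad v_2=\frac{f_j^*}{1-f_jf_j^*}.
\end{equation}
Thus all $v_\nu$ have degree at most $0$, $\deg v_1=0$, and $\deg v_0\ge-C$. By \eqref{eq:rec},
\begin{equation}\label{eq:Phirec}
\lambda_j\,\Phi_{j+1}(s,t)=\Phi_j(a_{j+1}s+t,\,-\lambda_js).
\end{equation}

\emph{Step 2: an arithmetic lower bound.} Choose an integer $d\ge1$ such that $d\lambda_j\in\cO_K$ and $da_j\in\cO_K[x]$ for all $j$, and put $z=1/(dx)$. Then $1/a_j\in dz\,\cO_K[[z]]$. The recursions for $f_j$ and $f_j^*$ show that both lie in $z\,\cO_K[[z]]$.

Choose $r_0\ge1$ such that $|a_j(x)|\ge2+2\max_l|\lambda_l|$ for all $j$ and all $|x|\ge r_0$, under every embedding of $K$. The same recursions show that $f_j$ and $f_j^*$ converge and have modulus at most $\frac12$ there, under every embedding. This is clear for the truncated fractions and follows for $f_j$ by passing to the limit. In particular $f$ converges, so it has finitely many singularities.

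Let $\varphi$ be $f$ or one of the products $v_0v_\nu$. Then $\varphi\in\cO_K[[z]]$, and every conjugate of $\varphi$ is bounded by $4$ for $|x|\ge r_0$. Hence $d^{k^2}H_k(\varphi)$ is an algebraic integer whose conjugates are at most $C^{k^2}$. Taking the norm, we find a constant $C_1>1$ such that
\begin{equation}\label{eq:liouville}
H_k(\varphi)=0\qquad\text{or}\qquad|H_k(\varphi)|\ge C_1^{-k^2}\qquad(k\ge1).
\end{equation}
For $\varphi=f$, this and Theorem~\ref{thm:KP} show that the continuation of $f$ is multivalued. So Theorem~\ref{thm:stahl} applies.

\emph{Step 3: cancellation across the arcs.} By \eqref{eq:v}, on a fixed annulus in $|x|\ge r_0$ the function $|v_0|=|q_jR_j/h_j|$ lies between two positive constants. Comparing with Lemma~\ref{lem:asym}(ii),(iii), we get $\|q_j\|_{\Delta_0}^2=|h_j|\,e^{o(n)}$. Since $h_j/h_{j-1}$ lies in a finite set, the bounds of Lemma~\ref{lem:asym} hold, up to factors $e^{o(n)}$, with $|h_j|^{1/2}$ as the normalizing constant for both indices $j$ and $j-1$. In particular $|v_\nu|\le e^{o(n)}$ on compact subsets of $D\setminus\{\infty\}$.

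Let $S'$ be the union of $S$ and of the zeros of $\rho$ on the arcs. It is compact and countable, so it has capacity $0$. Let $U$ be a neighbourhood as in Theorem~\ref{thm:stahl}(ii) of a point of $\Delta\setminus S'$, so small that $\rho$ has no zeros in it. Put $\ell^\pm=R_j^\pm s+R_{j-1}^\pm t$. Since $q_js+q_{j-1}t=(\ell^+-\ell^-)/\rho$,
\[
\Phi_j=\pm\frac{(\ell^\pm)^2}{h_j\rho}\mp\frac{\ell^+\ell^-}{h_j\rho}\qquad\text{on }U^\pm .
\]
By Lemma~\ref{lem:asym}(iv), the coefficients of the first term are at most $e^{-2ng+o(n)}$ on $U^\pm$. Those of $\ell^+\ell^-/(h_j\rho)$ are holomorphic in $U$ and at most $e^{o(n)}$.

Let $\varphi=v_0v_\nu$, and let $\psi$ be the product of the two corresponding coefficients of $\ell^+\ell^-/(h_j\rho)$. The sign $\mp$ disappears in this product, so
\begin{equation}\label{eq:cancel}
|\psi|\le e^{o(n)}\ \text{ on }U,\qquad|\varphi-\psi|\le e^{-2ng+o(n)}\ \text{ on }U\setminus\Delta,
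\end{equation}
uniformly on compact subsets of $U$. The function $\psi$ does not change when the two sides of the arc are interchanged. So the local functions $\psi$ fit together to a holomorphic function on a neighbourhood $\cN$ of $\Delta\setminus S'$ that does not depend on $j$.

\emph{Step 4: vanishing of Hankel determinants.} Put $\theta=1/(2C_1)$, and choose a compact neighbourhood $E$ of $S'$ with $\cp E<\theta$. Let $\sigma_1$ be a smooth function that is $0$ near $S'$ and $1$ outside $E$. Let $\sigma_2$ be a smooth function with compact support in $\cN$ that is $1$ near $\Delta\cap\operatorname{supp}\sigma_1$. Then
\[
\tilde\varphi=\sigma_1\bigl((1-\sigma_2)\varphi+\sigma_2\psi\bigr)
\]
is smooth on $\C$ and equal to $\varphi$ near $\infty$, and
\[
\bar\partial\tilde\varphi=(\bar\partial\sigma_1)\bigl((1-\sigma_2)\varphi+\sigma_2\psi\bigr)+\sigma_1(\bar\partial\sigma_2)(\psi-\varphi).
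\]
The first term is supported in $E$ and is at most $e^{o(n)}$. The second is supported in a fixed compact subset of $D\setminus\{\infty\}$, on which $g$ has a positive minimum. By \eqref{eq:cancel} it is at most $e^{-cn}$ for some $c>0$ and all large $n$. Let the disc $|x|\le r_1$, with $r_1\ge1$, contain $E$ and the support of $\sigma_2$. For every polynomial $P$, Stokes' theorem gives
\[
|L_\varphi(P)|=\frac1\pi\Bigl|\iint P\,\bar\partial\tilde\varphi\;dA\Bigr|\le e^{o(n)}\Bigl(\|P\|_E+e^{-cn}\max_{|x|\le r_1}|P|\Bigr).
\]
The monic Fekete polynomials $T_l$ of $E$ satisfy $\|T_l\|_E\le C\theta^l$, and $|T_l|\le(2r_1)^l$ on the disc. Fix $0<\delta\le1$ with $(2r_1/\theta)^{2\delta}\le e^c$. Then $|L_\varphi(T_iT_l)|\le e^{o(n)}\theta^{i+l}$ for $i,l\le\delta n$. Computing the Hankel determinants in the basis $(T_l)$, we obtain
\[
|H_k(\varphi)|\le k!\,e^{k\,o(n)}\,\theta^{k(k-1)}<C_1^{-k^2}\qquad(\delta n/100<k\le\delta n)
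\]
for large $n$. By \eqref{eq:liouville} all these determinants vanish.

\emph{Step 5: the quadratic equation.} Apply Lemma~\ref{lem:gap} to the three series $v_0v_\nu$, and let $Z\in K[x]$ be the product of the three polynomials that it provides. With $\mu_j=Zv_0$ we get
\begin{equation}\label{eq:Psi}
\Psi_j=\mu_j\Phi_j+O(x^{-\delta n/2}),\qquad-C\le\deg\mu_j\le\delta n/30,
\end{equation}
coefficientwise, where $\Psi_j(s,t)$ is a quadratic form with coefficients in $K[x]$ of degree at most $\delta n/30$. Since $\deg v_1=0$, we have $\Psi_j\ne0$ for large $j$.

By \eqref{eq:Phirec} and \eqref{eq:Psi}, each of the forms $\Psi_j(a_{j+1}s+t,-\lambda_js)$ and $\Psi_{j+1}(s,t)$ is a multiple of $\Phi_{j+1}$ up to $O(x^{-\delta n/2+C})$. The $2\times2$ minors of their coefficient vectors are therefore $O(x^{\delta n/30-\delta n/2+C})$. These minors are polynomials, so they vanish for large $j$. Hence the two forms are proportional over $K(x)$.

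Define a form $\cQ_j$ by
\[
\Psi_j(s,t)=\cQ_j(p_js+p_{j-1}t,\ q_js+q_{j-1}t).
\]
The substitution has the constant determinant $h_j$, so $\cQ_j$ has coefficients in $K[x]$. By \eqref{eq:rec} and the proportionality just proved, $\cQ_j$ and $\cQ_{j+1}$ are proportional for large $j$. Thus $\cQ_j=z_j\cQ$, with a fixed non-zero form $\cQ$ whose coefficients are coprime polynomials, and with $z_j\in K[x]\setminus\{0\}$. Substituting $(s,t)=(R_{j-1},-R_j)$ and using \eqref{eq:basic}, we find
\[
z_j\,h_j^2\,\cQ(f,1)=\Psi_j(R_{j-1},-R_j)=O(x^{\delta n/30-2n}).
\]
Letting $j\to\infty$ gives $\cQ(f,1)=0$. So $f$ is quadratic.

\emph{Step 6: periodicity.} Write $\cQ(\xi,\eta)=A(\xi-f\eta)(\xi-\bar f\eta)$ with $A\in K[x]$ and $\bar f\in K((1/x))$. After the substitution $\xi=p_js+p_{j-1}t$, $\eta=q_js+q_{j-1}t$, the factor $\xi-f\eta$ becomes $-(R_js+R_{j-1}t)$, with coefficients $O(x^{-n})$. The factor $\xi-\bar f\eta$ has coefficients $O(x^{n+C})$. The resulting form thus has polynomial coefficients of bounded degree, and it vanishes at $(s,t)=(1,-f_j)$.

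Hence the tails $f_j$ are functions of bounded degree on the curve with function field $K(x,f)$, and so are their differences. A non-zero difference $f_i-f_j$ therefore vanishes at infinity to bounded order. On the other hand, $f_i-f_j=O(x^{-2m})$ if the first $m$ letters of $f_i$ and $f_j$ agree. So $f_j$ is determined by a bounded number of its letters, and there are only finitely many tails. Two of them coincide, and by the uniqueness of the expansion \eqref{eq:CF} it is eventually periodic. \qed

\section{Further remarks}\label{sec:remarks}

\begin{remark}[The analytic hypothesis]
Take $\lambda_j=1$ and $a_{j+1}=x-s_j$ in \eqref{eq:CF}, with arbitrary $s_j\in\{0,1\}$. This gives uncountably many convergent integer series with $H_n=1$ for all $n$. So Theorem~\ref{thm:main} fails without a hypothesis on the continuation of $f$. Among these series, those with finitely many singularities are exactly those for which $(s_j)$ is eventually periodic. Indeed, over a number field the argument of \S\ref{ss:proofalpha} uses D-finiteness only to know that the singularities are finite in number.
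\end{remark}

\begin{remark}[Ternary trees]
The series with $b_n=\frac1{2n+1}\binom{3n}n$ is cubic, and $\Delta=[0,27/4]$. Theorem~\ref{thm:growth} gives $\limsup|H_n|^{1/n^2}=27/16$, in accordance with the product formula of \cite{GX}. By Theorem~\ref{thm:main}, growth of this order is unavoidable for integer series of degree at least three.
\end{remark}

\begin{remark}[What remains open]
Theorem~\ref{thm:main} does not cover divergent D-finite series, or series whose coefficients have denominators. It shows that an algebraic integer series is at most quadratic if its Hankel determinants satisfy a Somos or Gale--Robinson recurrence and are bounded by $e^{o(n^2)}$, as in \cite{Sun,HP}. General solutions of such recurrences grow faster. We do not know whether the bound can be dropped from this statement.
\end{remark}

\end{document}
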